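\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\Nge}{\operatorname{Nge}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\inp}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\lb}{\mathtt{[}}
\newcommand{\rb}{\mathtt{]}}
\newcommand{\sub}{\sqsubseteq}
\newcommand{\der}{\Rightarrow^*}
\renewcommand{\geq}{\geqslant}
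\renewcommand{\leq}{\leqslant}

\begin{document}

\title[The non-generators do not form a principal cone]{The context-free non-generators do not form a principal cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A context-free language is a non-generator if some context-free language cannot be obtained from it by a rational transduction. We prove Greibach's conjecture that the non-generators do not form a principal cone. In fact, no algorithm can list grammars for exactly these languages. The proof takes a finite family of switchable sets, resembling that in the Substitution Lemma of Duncan, Elder, Frenkel and Lyu, and turns it into a certificate that an instance of Post's correspondence problem has no solution.

In contrast, every family of non-generators which can be listed lies in a principal cone of non-generators that is closed under substitution. It follows that there are infinitely many substitution-closed principal cones strictly between the regular and the context-free languages.
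\end{abstract}

\maketitle

\section{Introduction}

Rational transductions are the classical means of comparing context-free languages (see for example \cite{Berstel}). A language $L$ \emph{dominates} each of its images under a rational transduction, and these images form the \emph{principal cone} generated by $L$. By the theorem of Chomsky and Sch\"utzenberger \cite{CS}, the Dyck language on two pairs of brackets dominates every context-free language. Context-free languages with this property are called \emph{generators}. The others, the \emph{non-generators}, form the largest proper subcone $\Nge$ of the context-free languages. Greibach \cite{GreibachChains} showed in 1970 that $\Nge$ is closed under substitution. The conjecture that it is not principal, that is, that no non-generator dominates all the others, goes back to her work and is one of the old open problems of the subject \cite{ABBN,BB}.

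The usual tool for proving that a cone is not principal is a strictly increasing hierarchy which exhausts it. For example, Greibach \cite{GreibachChains} obtained such a hierarchy by iterating substitution on any full AFL which is not already closed under substitution. This deals with the substitution closure of the linear languages, known as the quasi-rational languages, and with the substitution closure of the linear and one-counter languages. However, Boasson \cite{Boasson73} proved that the latter family is smaller than $\Nge$. In a later study of substitution and non-generators he constructed a single non-generator which dominates every quasi-rational language \cite{Boasson85} (see also \cite{BB,RV}). Meanwhile Beauquier \cite{Beauquier} gave a structural characterisation of the generators. To our knowledge the conjecture itself has remained open.

In this article we prove Greibach's conjecture (Corollary~\ref{cor:main}). We deduce it from a stronger statement: every list of grammars for non-generators which is produced by an algorithm misses some non-generator (Theorem~\ref{thm:main}).

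One step of our proof resembles the Substitution Lemma of Duncan, Elder, Frenkel and Lyu \cite{DEFL}. Its key idea is that the pieces of a word which are read on one side of a cut in an accepting run fall into finitely many \emph{switchable} sets, any member of which can replace any other. In \cite{DEFL} this finiteness is used to show that certain languages are not multiple context-free. Here we use a similar finiteness property to build finite certificates. We need only the context-free case, which, as observed in \cite{DEFL}, rests on Ogden's lemma, but we need it in an exact and effective form (Lemma~\ref{lem:switch}). To each instance $I$ of Post's correspondence problem we attach a context-free language $M_I$ which is a generator exactly when $I$ has a solution. The switchable sets of any grammar for $M_I$ pass a certain decidable test, and if $I$ has a solution then every grammar which passes the test defines a generator. A list of all non-generators would therefore let us list the instances with no solution.

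A natural attempt at the conjecture is to prove that the regular and the context-free languages are the only non-trivial principal cones of context-free languages closed under substitution. In Section~\ref{sec:principal} we show that this is false. Every family of non-generators which can be listed is dominated by one non-generator (Theorem~\ref{thm:bound}), which extends Boasson's result on quasi-rational languages. Moreover every non-generator lies in a substitution-closed principal cone contained in $\Nge$ (Theorem~\ref{thm:closed}).

Several other ingredients come from earlier work. The device of turning a generator into a non-generator by adjoining a simple language of ill-formed words appears in Boasson's construction \cite{Boasson85}. Our test is decidable thanks to theorems of Knuth \cite{Knuth} and of Chambart and Schnoebelen \cite{PEP}. The link between complete languages and effective enumerations is familiar in complexity theory (see for example \cite{HH}). Section~\ref{sec:principal} uses Greibach's hardest language \cite{GreibachHardest} and the invalid computations of Hartmanis \cite{Hartmanis}.

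\section{Preliminaries}

We write $\N_0$ for the non-negative integers, $[i,j]$ for the set of integers from $i$ to $j$, $\varepsilon$ for the empty word and $|w|$ for the length of a word $w$. All alphabets are finite subsets of one fixed countable set of letters. \emph{Grammar} means context-free grammar, and $L(G)$ is the language of the grammar $G$. A morphism of free monoids is \emph{uniform} if the images of all letters have the same length.

\subsection{Transducers, cones and generators}

A \emph{transducer} $\tau$ is a finite directed graph, whose vertices are called states, with one initial state and a set of final states. Each edge carries an input and an output, each of which is a letter or $\varepsilon$. Concatenating these along a path $\gamma$ gives words $\inp(\gamma)$ and $\out(\gamma)$. A path is \emph{successful} if it leads from the initial state to a final state, and for a language $L$ we put
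\[\tau(L)=\{\out(\gamma)\mid \gamma\text{ is successful and }\inp(\gamma)\in L\}.\]
A relation is \emph{rational} if it is the set of pairs $(\inp(\gamma),\out(\gamma))$ for the successful paths of some transducer. Rational relations are closed under composition and inversion. Morphisms, inverse morphisms and intersections with regular languages can all be carried out by transducers.

We say $L$ \emph{dominates} $L'$ if $L'=\tau(L)$ for some transducer $\tau$. A \emph{cone} is a family which contains every language dominated by one of its members, and the \emph{principal cone} $\cC(L)$ consists of the languages dominated by $L$. A context-free language is a \emph{generator} if it dominates all context-free languages, and $\Nge$ is the family of context-free languages which are not generators.

Let $F$ be the free group on $\{a,b\}$, and write $\bar a,\bar b$ for the inverse letters. Let $W\subseteq\{a,\bar a,b,\bar b\}^*$ be the set of words equal to $1$ in $F$. Let $D$ be the Dyck language, given by $S\to\varepsilon\mid aS\bar aS\mid bS\bar bS$.

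\begin{proposition}[See for example \cite{Berstel}]\label{prop:basic}
The following hold.
\begin{enumerate}
\item The context-free languages form a cone, and a grammar for $\tau(L)$ can be computed from $\tau$ and a grammar for $L$.
\item The linear languages form a cone which is closed under union and does not contain every context-free language. In particular, linear languages are non-generators.
\item The languages $D$ and $W$ are generators.
\end{enumerate}
\end{proposition}

A \emph{substitution} $\sigma$ assigns a language to each letter, and is extended to words by concatenation and to languages by union. A family is \emph{closed under substitution} if it contains $\sigma(L)$ whenever it contains $L$ and the image of every letter. To avoid confusion, we call the replacement of factors in \cite{DEFL} \emph{switching}.

\begin{theorem}[\cite{GreibachChains}; see also \cite{Berstel}]\label{thm:Greibach}
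The cone $\Nge$ is closed under substitution. In particular it is closed under union, concatenation and Kleene star.
\end{theorem}

\begin{definition}[Enumerable family]
A family $\cF$ of context-free languages is \emph{enumerable} if there is a computable sequence of grammars $G_0,G_1,\dots$ with $\cF=\{L(G_j)\mid j\in\N_0\}$.
\end{definition}

Note that the sequence need contain only one grammar for each member of $\cF$.

\begin{remark}\label{rmk:enumerable}
If $L$ is context-free then $\cC(L)$ is enumerable, since we can list all transducers and apply Proposition~\ref{prop:basic}. Likewise the \emph{principal full AFL} generated by $L$, which is the closure of $\{L\}$ under transducers, union, concatenation and star, is enumerable.
\end{remark}

We use freely that one can decide whether a context-free language is empty, and whether it is contained in a given regular language. By the effective form of Parikh's theorem \cite{Parikh}, one can also decide whether the letter counts of all its words satisfy a given linear equation or inequality. We need Ogden's lemma in the following form.

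\begin{lemma}[Ogden's lemma \cite{Ogden}]\label{lem:Ogden}
From a grammar $G$ with start symbol $S$ one can compute $n\geq1$ with the following property. If at least $n$ positions of $w\in L(G)$ are marked, then there are a non-terminal $Y$ and a factorisation $w=w_0uw_1vw_2$ such that $uv$ contains a marked position and
\[S\der w_0Yw_2,\qquad Y\der uYv,\qquad Y\der w_1.\]
\end{lemma}

\subsection{Parenthesis languages}

A \emph{parenthesis grammar} is a grammar in which every rule has the form $Y\to\lb\,\omega\,\rb$, where $\lb$ and $\rb$ are two fixed terminals and $\omega$ is a non-empty string containing neither of them. The next result builds on work of McNaughton \cite{McNaughton}.

\begin{theorem}[\cite{Knuth}]\label{thm:Knuth}
Given an arbitrary grammar $G$ and a parenthesis grammar $G'$, it is decidable whether $L(G)=L(G')$.
\end{theorem}

Throughout, $B=\{\lb,\rb,e,a,\bar a,b,\bar b\}$, and $E\subseteq B^*$ is the language of the parenthesis grammar
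\begin{equation}\label{eq:E}
S\to\lb e\rb\ \mid\ \lb aS\bar aS\rb\ \mid\ \lb bS\bar bS\rb.
\end{equation}
The \emph{height} $\hgt(x)$ of $x\in B^*$ is the number of letters $\lb$ in $x$ minus the number of letters $\rb$. The \emph{depth} of $x$ is the greatest height of a prefix of $x$. We put
\[Z_+=\{x\in B^*\mid\hgt(x)>0\},\qquad Z_-=\{x\in B^*\mid\hgt(x)<0\}.\]
These languages are context-free. Words of $E$ have height $0$, so $E$, $Z_+$ and $Z_-$ are pairwise disjoint.

\begin{lemma}\label{lem:E}
The language $E$ is a generator and has finitely many words of each depth. If $uy^nv\in E$ for all $n\geq 1$, then $y=\varepsilon$.
\end{lemma}

\begin{proof}
Erasing $\lb$, $\rb$ and $e$ maps $E$ onto $D$, so $E$ is a generator. The depth of a word of $E$ bounds the height of its derivation tree, which gives the second claim. If all the words $uy^nv$ lie in $E$ then $\hgt(y)=0$, so they have bounded depth. There are then only finitely many of them, and so $y=\varepsilon$.
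\end{proof}

\subsection{Subwords and Post's problems}

An \emph{instance} of Post's correspondence problem is a pair $I=(g,h)$ of morphisms $A^*\to\Delta^*$, where $A$ and $\Delta$ are non-empty alphabets. A \emph{solution} is a word $w\in A^+$ with $g(w)=h(w)$. The set of instances with a solution is recursively enumerable but not decidable \cite{Post}. Hence the set of instances with no solution is not recursively enumerable.

Write $u\sub v$ if $u$ can be obtained from $v$ by deleting letters, not necessarily consecutive ones. Replacing equality by $\sub$ gives a decidable problem, even in the presence of a regular constraint.

\begin{theorem}[\cite{PEP}; see also \cite{KS}]\label{thm:PEP}
Given morphisms $f_1,f_2\colon\Sigma^*\to\Delta^*$ and a regular language $R\subseteq\Sigma^*$, it is decidable whether $f_1(w)\sub f_2(w)$ for some $w\in R$.
\end{theorem}

The \emph{upward closure} of $K\subseteq\Delta^*$ is $\{v\in\Delta^*\mid u\sub v\text{ for some }u\in K\}$, and the \emph{downward closure} is defined dually.

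\begin{theorem}[\cite{vL}]\label{thm:vL}
The upward and downward closures of a context-free language are regular, and finite automata for them can be computed from a grammar.
\end{theorem}

\section{Preliminary results: switchable sets, tags, finite output}\label{sec:prelim}

Let $I=(g,h)$ be an instance, with $g,h\colon A^*\to\Delta^*$. Let $\widetilde A=\{\tilde\alpha\mid\alpha\in A\}$ be a copy of $A$, and put $\Theta=A\sqcup\widetilde A\sqcup\{\#\}$. Let $c,d$ be two further letters. We assume that $\Theta$, $B$ and $\{c,d\}$ are pairwise disjoint.

\begin{definition}[Guarded language]
A language is \emph{guarded} if it is contained in
\[\{c^ntd^nx\mid n\geq1,\ t\in\Theta^*,\ x\in B^*\}.\]
\end{definition}

This amounts to inclusion in $c^+\Theta^*d^+B^*$ together with one equation between letter counts, so we can decide whether a grammar has a guarded language.

The letters $c$ and $d$ force every derivation tree of a guarded word with $n$ large to have a vertex which separates $t$ from $x$. The sets $C_i$ in the next lemma collect the words $t$ which can be switched at such a vertex. They play the part of the up-sets of \cite{DEFL}. We also record the set $X_i$ of contexts in which the switch can be made, and we compute grammars for both.

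\begin{lemma}[Effective switching]\label{lem:switch}
There is an algorithm which, given a grammar $G$ with $L(G)$ guarded, computes integers $n\geq1$ and $m\geq0$ and grammars for non-empty languages $C_1,\dots,C_m\subseteq\Theta^*$ and $X_1,\dots,X_m\subseteq B^*$ such that
\begin{equation}\label{eq:switch}
\{(t,x)\in\Theta^*\times B^*\mid c^ntd^nx\in L(G)\}=\bigcup_{i=1}^m C_i\times X_i.
\end{equation}
\end{lemma}

\begin{proof}
Let $n$ be given by Lemma~\ref{lem:Ogden}. For each non-terminal $Y$ and all $j,k\in[1,n]$ put
\begin{align*}
C(Y,j,k)&=\{t\in\Theta^*\mid Y\der c^jtd^k\},\\
X(Y,j,k)&=\{x\in B^*\mid S\der c^{n-j}Yd^{n-k}x\}.
\end{align*}
The first language is the image of the language of $Y$ under a transducer. The second is the image under a transducer of the language obtained by adding to $G$ a rule $Y\to\square$, with $\square$ a new terminal. So we can compute grammars for both. Let $(C_i,X_i)$ run through the pairs $(C(Y,j,k),X(Y,j,k))$ in which both languages are non-empty. Composing derivations shows that the right side of \eqref{eq:switch} is contained in the left side.

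Conversely, suppose $w=c^ntd^nx\in L(G)$. Mark the letters $c$, and take $Y$ and $w=w_0uw_1vw_2$ as in Lemma~\ref{lem:Ogden}. The word $w_0u^2w_1v^2w_2$ belongs to a guarded language. As $uv$ contains $c$, it therefore also contains $d$. Moreover $u^2$ and $v^2$ are factors of a word of $c^*\Theta^*d^*B^*$, so each of $u,v$ lies in one of $c^*$, $\Theta^*$, $d^*$, $B^*$. Hence $u\in c^+$ and $v\in d^+$. It follows that $uw_1v=c^jtd^k$ for some $j,k\in[1,n]$, with $w_0=c^{n-j}$ and $w_2=d^{n-k}x$. Thus $t\in C(Y,j,k)$ and $x\in X(Y,j,k)$.
\end{proof}

Next we describe the words which will take the place of $t$.

\begin{definition}[Tags]
For $v=\alpha_1\cdots\alpha_k\in A^*$ write $\tilde v=\tilde\alpha_k\cdots\tilde\alpha_1$. A \emph{tag} is a word $\langle u,v\rangle=u\#\tilde v$ with $u,v\in A^*$. Define
\begin{align*}
T&=\{\langle w,w\rangle\mid w\in A^+\},\\
P_+&=\{\langle u,v\rangle\mid g(u)\not\sub h(v)\},\\
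P_-&=\{\langle u,v\rangle\mid |g(u)|<|h(v)|\}.
\end{align*}
\end{definition}

Words $p$ and $q$ are equal exactly when $p\sub q$ and $|p|\geq|q|$. Therefore
\begin{equation}\label{eq:solutions}
T\setminus(P_+\cup P_-)=\{\langle w,w\rangle\mid w\text{ is a solution of }I\}.
\end{equation}

\begin{example}
Let $A=\{1,2\}$ and $\Delta=\{\mathsf x,\mathsf y\}$, with $g(1)=\mathsf{xy}$, $h(1)=\mathsf{yx}$, $g(2)=\mathsf x$ and $h(2)=\mathsf{xx}$. If $w$ contains the letter $2$ then $\langle w,w\rangle\in P_-$, and if $w\in1^+$ then $\langle w,w\rangle\in P_+$. So this instance has no solution.
\end{example}

\begin{lemma}\label{lem:linear}
The languages $T$, $P_+$ and $P_-$ are linear, and grammars for them can be computed from $I$.
\end{lemma}

\begin{proof}
If $\rho\subseteq A^*\times A^*$ is rational then $\{\langle u,v\rangle\mid(u,v)\in\rho\}$ is linear. Indeed, take the states of a transducer for $\rho$ as non-terminals, with a rule $q\to u\,q'\,\tilde v$ for each edge from $q$ to $q'$ with input $u$ and output $v$, and a rule $q\to\#$ for each final state $q$.

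Equality on $A^+$ is rational, and so is the relation $|u|<|v|$ on $\Delta^*$. By embedding letters greedily from the left, we see that $u\not\sub v$ if and only if $u$ has a prefix $\delta_1\cdots\delta_k\delta$, with $k\geq0$ and $\delta_1,\dots,\delta_k,\delta\in\Delta$, such that
\[v\in(\Delta\setminus\{\delta_1\})^*\delta_1\cdots(\Delta\setminus\{\delta_k\})^*\delta_k\,(\Delta\setminus\{\delta\})^*.\]
So $\not\sub$ is rational too. Composing the last two relations with $g$ and $h^{-1}$ finishes the proof.
\end{proof}

We split the inequality $g(u)\neq h(v)$ into two conditions because each of them can be tested on a whole context-free set of tags at once.

\begin{lemma}[Three tests]\label{lem:tests}
Given $I$ and grammars for languages $C\subseteq\Theta^*$ and $N\subseteq\Theta^*B^*$, each of the following is decidable:
\begin{enumerate}
\item\label{it:minus} whether $C\subseteq P_-$;
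\item\label{it:plus} whether $C\subseteq P_+$;
\item\label{it:TE} whether $N=TE$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first two parts, we begin by checking that $C$ is contained in the regular language of all tags. We may assume that it is, and that $C\neq\emptyset$.

\smallskip
\noindent(\ref{it:minus}): The condition $|g(u)|<|h(v)|$ is a linear inequality in the letter counts of $\langle u,v\rangle$.

\smallskip
\noindent(\ref{it:plus}): We must decide whether the relation
\[\rho=\{(g(u),h(v))\mid\langle u,v\rangle\in C\}\]
meets the relation $\sub$. Take a grammar for $C$ in Chomsky normal form with no useless non-terminals, and write $L(Y)$ for the language of a non-terminal $Y$. Each tag contains $\#$ exactly once. So either every word of $L(Y)$ contains $\#$, in which case we call $Y$ \emph{central}, or none does.

Form a directed graph on the central non-terminals, with edges labelled by pairs of context-free languages. For central $Y$ and $Y'$, there is an edge from $Y$ to $Y'$
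\begin{itemize}
\item labelled $\bigl(g(L(Y'')),\{\varepsilon\}\bigr)$ for each rule $Y\to Y''Y'$;
\item labelled $\bigl(\{\varepsilon\},\{h(v)\mid\tilde v\in L(Y'')\}\bigr)$ for each rule $Y\to Y'Y''$.
\end{itemize}
Here $L(Y'')\subseteq A^*$ in the first case and $L(Y'')\subseteq\widetilde A^*$ in the second. Consider the paths from the start symbol to a non-terminal $Y$ which has a rule $Y\to\#$. Following the branch of a derivation tree which ends at $\#$ shows that $\rho$ is the union, over these paths, of the sets $K_1\cdots K_l\times K_1'\cdots K_l'$, where $(K_1,K_1'),\dots,(K_l,K_l')$ are the labels along the path.

Replace the first language of every label by its upward closure and the second by its downward closure, and let $\rho'\supseteq\rho$ be the resulting relation. For each $(p',q')\in\rho'$ there is $(p,q)\in\rho$ with $p\sub p'$ and $q'\sub q$. Hence $\rho'$ meets $\sub$ if and only if $\rho$ does. By Theorem~\ref{thm:vL} we can compute a transducer for $\rho'$. Now apply Theorem~\ref{thm:PEP}, where $\Sigma$ is the set of edges of this transducer, $R$ is the set of successful paths, $f_1=\inp$ and $f_2=\out$.

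\smallskip
\noindent(\ref{it:TE}): Let $\eta$ be the morphism which fixes the letters of $B$ and satisfies
\[\eta(\alpha)=\lb\alpha,\qquad\eta(\tilde\alpha)=\tilde\alpha\rb\quad(\alpha\in A),\qquad\eta(\#)=\lb\#\rb.\]
It is injective on $\Theta^*B^*$, because deleting all letters of $B$ from $\eta(tx)=\eta(t)x$ recovers $t$, which then determines $x$. So $N=TE$ if and only if $\lb\,\eta(N)\,\rb=\lb\,\eta(TE)\,\rb$. The last language is generated from $S_0$ by the rules \eqref{eq:E} together with
\[S_0\to\lb YS\rb,\qquad Y\to\lb\alpha Y\tilde\alpha\rb\mid\lb\alpha Y_0\tilde\alpha\rb\quad(\alpha\in A),\qquad Y_0\to\lb\#\rb.\]
This is a parenthesis grammar, so Theorem~\ref{thm:Knuth} applies.
\end{proof}

The last lemma of this section says that once $Z_+$ or $Z_-$ has been added to $E$, a transducer can no longer extract an infinite part of $E$.

\begin{lemma}[Finite output]\label{lem:finite}
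Let $Z$ be $Z_+$ or $Z_-$, and let $N$ be $Z$ or $E\cup Z$. Let $q$ be a state of a transducer, and let $\Pi$ be the set of paths from $q$ to a final state with input in $N$. Suppose there is a word $u$ such that $u\out(\gamma)\in E$ for all $\gamma\in\Pi$. Then $\{\out(\gamma)\mid\gamma\in\Pi\}$ is finite.
\end{lemma}

\begin{proof}
Let $s$ be the number of states, and let $\ell$ be the greatest length of a word of $E$ of depth less than $2s$. Define the \emph{weight} of a path with input $x\in B^*$ to be $\hgt(x)$ if $Z=Z_+$, and $-\hgt(x)$ if $Z=Z_-$. Every path in $\Pi$ has non-negative weight, and every path of positive weight from $q$ to a final state is in $\Pi$.

Let $\gamma\in\Pi$. Follow $\gamma$, and remove a cycle each time a state is repeated. This divides the edges of $\gamma$ into a path $\gamma_0$ with fewer than $s$ edges and cycles $\kappa_1,\dots,\kappa_k$ with at most $s$ edges each. Each $\kappa_j$ is based at a state on $\gamma$, so we can insert $\kappa_j^n$ into $\gamma$ at a fixed place. If this gives a path in $\Pi$ for every $n\geq1$, then $\out(\kappa_j)=\varepsilon$ by Lemma~\ref{lem:E}.

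Suppose first that some $\kappa_i$ has positive weight. Inserting $\kappa_i^n$ gives a path in $\Pi$, so $\out(\kappa_i)=\varepsilon$. For any $j$ and $n$, we obtain a path in $\Pi$ by inserting $\kappa_j^n$ and then sufficiently many copies of $\kappa_i$. These copies do not affect the output, so Lemma~\ref{lem:E} gives $\out(\kappa_j)=\varepsilon$ as well. Thus $|\out(\gamma)|<s$.

Now suppose that no $\kappa_j$ has positive weight. Since $\gamma$ has non-negative weight and $\gamma_0$ has weight less than $s$, the absolute values of the weights of the cycles sum to less than $s$. There are two possibilities.
\begin{itemize}
\item If $\inp(\gamma)\in Z$, then inserting cycles of weight $0$ keeps us in $\Pi$. So fewer than $s$ of the cycles have non-empty output.
\item If $\inp(\gamma)\in E$, note that each initial segment of $\gamma$ consists of some of the cycles $\kappa_j$ and fewer than $s$ other edges. So $\inp(\gamma)$ has depth less than $2s$, and hence length at most $\ell$. Inserting cycles with empty input keeps us in $\Pi$, so at most $\ell$ of the cycles have non-empty output.
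\end{itemize}
In all cases $|\out(\gamma)|\leq s(1+s+\ell)$.
\end{proof}

\section{Greibach's conjecture}\label{sec:main}

In this section we prove that $\Nge$ is not enumerable. We keep the notation of Section~\ref{sec:prelim}. For $K\subseteq\Theta^*$ put $\widehat K=\{c^ntd^n\mid n\geq1,\ t\in K\}$, and note that $\widehat K$ is linear whenever $K$ is.

\begin{definition}[The language of an instance]
For an instance $I$, let
\[M_I=\widehat T\,E\ \cup\ \widehat{P_+}\,Z_+\ \cup\ \widehat{P_-}\,Z_-.\]
\end{definition}

This language is guarded, and by Lemma~\ref{lem:linear} a grammar for it can be computed from $I$.

\begin{proposition}\label{prop:MI}
The language $M_I$ is a generator if and only if $I$ has a solution.
\end{proposition}

\begin{proof}
If $w$ is a solution, then by \eqref{eq:solutions} we have $\{x\in B^*\mid c\langle w,w\rangle dx\in M_I\}=E$. So $M_I$ dominates $E$ and is a generator.

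Now assume that $I$ has no solution, so that $T\subseteq P_+\cup P_-$. Suppose for contradiction that $\tau(M_I)=E$ for some transducer $\tau$. For a state $q$ and a language $N$, let $\tau_q(N)$ be the set of outputs of paths from the initial state to $q$ with input in $N$. Let $\tau^q(N)$ be the set of outputs of paths from $q$ to a final state with input in $N$. Then
\begin{equation}\label{eq:split}
E=\bigcup_q\Bigl(\tau_q(\widehat T)\,\tau^q(E)\ \cup\ \tau_q(\widehat{P_+})\,\tau^q(Z_+)\ \cup\ \tau_q(\widehat{P_-})\,\tau^q(Z_-)\Bigr).
\end{equation}
We claim that in each product whose first factor is non-empty, the second factor is finite.

If $u\in\tau_q(\widehat{P_\pm})$ then $u\,\tau^q(Z_\pm)\subseteq E$, so $\tau^q(Z_\pm)$ is finite by Lemma~\ref{lem:finite}. If $u\in\tau_q(\widehat T)$, choose a path from the initial state to $q$ with output $u$ and input $y\in\widehat T$. Then $y$ also lies in $\widehat{P_+}$ or $\widehat{P_-}$, so $y(E\cup Z)\subseteq M_I$, where $Z$ is $Z_+$ or $Z_-$ respectively. Hence $u\,\tau^q(E\cup Z)\subseteq E$, and $\tau^q(E)$ is finite by Lemma~\ref{lem:finite}. This proves the claim.

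The first factors in \eqref{eq:split} are linear, by Lemma~\ref{lem:linear} and Proposition~\ref{prop:basic}. The product of a linear language and a finite language is linear, so $E$ is linear. This is impossible, as $E$ is a generator.
\end{proof}

Equivalence of grammars is undecidable, so we cannot simply search a list for a grammar whose language is $M_I$. The next definition gives a decidable replacement for the condition $L(G)=M_I$.

\begin{definition}[Matching]\label{def:match}
A grammar $G$ \emph{matches} the instance $I$ if $L(G)$ is guarded and, for the languages $C_i,X_i$ with $i\in[1,m]$ computed in Lemma~\ref{lem:switch}, there are disjoint sets $J,J'\subseteq[1,m]$ such that
\begin{enumerate}
\item[(a)] for each $i\in[1,m]\setminus J$, either $C_i\subseteq P_+$ or $C_i\subseteq P_-$;
\item[(b)] $\displaystyle\bigcup_{i\in J}C_iX_i\ \cup\ \bigcup_{i\in J'}C_iE\ =\ TE$.
\end{enumerate}
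\end{definition}

\begin{lemma}\label{lem:match}
Let $G$ be a grammar and $I$ an instance.
\begin{enumerate}
\item\label{it:dec} It is decidable, given $G$ and $I$, whether $G$ matches $I$.
\item\label{it:complete} If $L(G)=M_I$ then $G$ matches $I$.
\item\label{it:sound} If $G$ matches $I$ and $I$ has a solution, then $L(G)$ is a generator.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent(\ref{it:dec}): We can decide whether $L(G)$ is guarded. If it is, there are finitely many choices of $J$ and $J'$, and for each of them conditions (a) and (b) are decidable by Lemma~\ref{lem:tests}.

\smallskip
\noindent(\ref{it:complete}): In this case \eqref{eq:switch} reads
\[(T\times E)\cup(P_+\times Z_+)\cup(P_-\times Z_-)=\bigcup_{i=1}^mC_i\times X_i.\]
Recall that $E,Z_+,Z_-$ are pairwise disjoint and that all $C_i$ and $X_i$ are non-empty. It follows that $X_i\subseteq E\cup Z_+\cup Z_-$, that $C_i\subseteq T$ if $X_i$ meets $E$, and that $C_i\subseteq P_\pm$ if $X_i$ meets $Z_\pm$. Put
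\[J=\{i\mid X_i\subseteq E\},\qquad J'=\{i\notin J\mid X_i\cap E\neq\emptyset\}.\]
If $i\notin J$ then $X_i$ meets $Z_+$ or $Z_-$, which gives (a). If $i\in J\cup J'$ then $C_i\subseteq T$, so the left side of (b) is contained in $TE$. Conversely, each pair $(t,x)\in T\times E$ lies in some $C_i\times X_i$. Then $X_i$ meets $E$, so $i\in J\cup J'$ and $tx$ belongs to the left side of (b).

\smallskip
\noindent(\ref{it:sound}): Let $w$ be a solution and let $t=\langle w,w\rangle$. By \eqref{eq:solutions} and (a), every index $i$ with $t\in C_i$ belongs to $J$. Since $t\in T$ and the alphabets $\Theta$ and $B$ are disjoint, \eqref{eq:switch} and (b) give
\[\{x\in B^*\mid c^ntd^nx\in L(G)\}=\bigcup_{i\in J,\ t\in C_i}X_i=E.\]
So $L(G)$ dominates $E$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\cF$ be an enumerable family of non-generators. Then there is an instance $I$ such that $M_I$ is a non-generator and $M_I\notin\cF$. In particular, $\Nge$ is not enumerable.
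\end{theorem}

\begin{proof}
Let $G_0,G_1,\dots$ be a computable sequence of grammars for the members of $\cF$. Let $\cI$ be the set of instances which are matched by some $G_j$. By Lemma~\ref{lem:match}~(\ref{it:dec}), $\cI$ is recursively enumerable. No $L(G_j)$ is a generator, so by Lemma~\ref{lem:match}~(\ref{it:sound}) no instance in $\cI$ has a solution.

The set of all instances with no solution is not recursively enumerable, so it contains an instance $I\notin\cI$. By Proposition~\ref{prop:MI} the language $M_I$ is a non-generator, and by Lemma~\ref{lem:match}~(\ref{it:complete}) it is different from every $L(G_j)$.
\end{proof}

\begin{corollary}[Greibach's conjecture]\label{cor:main}
The family $\Nge$ is neither a principal cone nor a principal full AFL.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Remark~\ref{rmk:enumerable}.
\end{proof}

\section{Principal cones of non-generators}\label{sec:principal}

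We now show that $\Nge$ nevertheless contains very large principal cones. Both constructions use the following theorem, which we state for a binary alphabet.

\begin{theorem}[The hardest context-free language \cite{GreibachHardest}]\label{thm:hardest}
There is a context-free language $H\subseteq\Gamma^*$ with the following property. From a grammar for $N\subseteq\{0,1\}^*$ one can compute words $y_0,y_1\in\Gamma^*$ such that, for all $k\geq1$ and $i_1,\dots,i_k\in\{0,1\}$,
\[i_1\cdots i_k\in N\quad\text{if and only if}\quad y_{i_1}\cdots y_{i_k}\in H.\]
\end{theorem}

Let $\cM$ be a deterministic one-tape Turing machine whose input is a number written in unary. Consider the computations of $\cM$ which halt with a pair $(y_0,y_1)$ of words over $\Gamma$ on the tape. The \emph{record} of such a computation is the list of its successive configurations, each followed by a separator. We write records in an alphabet which contains neither $0$ nor $1$, and let $\Omega$ be this alphabet together with $0$ and $1$. Every record has length at least $2$.

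For a record $r$ with output $(y_0,y_1)$, define an injective uniform morphism $\psi_r\colon\{0,1\}^*\to\Omega^*$ by $\psi_r(i)=ir$, and put
\[V_r=\psi_r(\{0,1\}^+),\qquad N_r=\{i_1\cdots i_k\in\{0,1\}^+\mid y_{i_1}\cdots y_{i_k}\in H\}.\]
The regular languages $V_r$ are pairwise disjoint. Let $V$ be their union, let $V^{\mathrm c}=\Omega^*\setminus V$, and define
\[U(\cM)=V^{\mathrm c}\cup\bigcup_r\psi_r(N_r).\]

\begin{lemma}\label{lem:U}
The language $V^{\mathrm c}$ is linear. The language $U(\cM)$ is context-free, and a grammar for it can be computed from $\cM$.
\end{lemma}

\begin{proof}
A word lies outside $V$ exactly when one of the following holds.
\begin{itemize}
\item It is not of the form $i_1r_1\cdots i_kr_k$, where $k\geq1$, $i_j\in\{0,1\}$, and each $r_j$ is a list of configurations which starts with an initial one and ends with a halting one of the required shape.
\item It has this form, and some configuration in some $r_j$ is followed by one which is not its successor.
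\item It has this form, and $r_j\neq r_{j+1}$ for some $j$.
\end{itemize}
The first condition is regular. As in \cite{Hartmanis}, the other two are checked by a pushdown automaton which guesses the error and uses its stack only once, to compare two positions or two lengths. Such a one-turn automaton accepts a linear language \cite{GS}, and the construction is effective.

A transducer reading $i_1r_1\cdots i_kr_k$ can output, for each $j$, the word with index $i_j$ in the pair displayed in the last configuration of $r_j$. Let $H'$ be the image of $H$ under the inverse of this transducer. Then $H'$ is context-free and $H'\cap V=\bigcup_r\psi_r(N_r)$. So $U(\cM)=V^{\mathrm c}\cup H'$.
\end{proof}

\subsection{Enumerable families}

When a transducer has outputs in $\{a,\bar a,b,\bar b\}^*$, the \emph{value} of a path is the element of $F$ represented by its output.

\begin{theorem}\label{thm:bound}
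For every enumerable family $\cF$ of non-generators there is a non-generator which dominates all members of $\cF$.
\end{theorem}

\begin{proof}
Let $K_0,K_1,\dots$ be the languages of a computable sequence of grammars for $\cF$. Encode the alphabet of $K_j$ by an injective uniform morphism $\beta_j$ into $\{0,1\}^*$, and put $K_j'=0000\,\beta_j(K_j)$. Then $K_j$ and $K_j'$ dominate each other. Let $\cM$ be a machine which on input $j$ computes the pair of words given by Theorem~\ref{thm:hardest} for $K_j'$. Let $r_j$ be the record of this computation, so that $N_{r_j}=K_j'$, and put $U=U(\cM)$. Since $U\cap V_{r_j}=\psi_{r_j}(K_j')$, the language $U$ dominates every $K_j$.

Suppose for contradiction that $\tau(U)=W$, where $\tau$ has input alphabet $\Omega$ and $s$ states. Let $Q_1$ be the set of states $q$ such that every successful path through $q$, whatever its input, has value $1$. The outputs of the successful paths which visit $Q_1$ form a regular language $R\subseteq W$.

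Let $r$ be a record with $|r|\geq s$, and let $\gamma$ be a successful path with input in $\psi_r(N_r)$. We claim that $\gamma$ visits $Q_1$. Write $\gamma=\gamma_1\gamma_2$ with $\inp(\gamma_1)=0r0r$, and let $q$ be the state where $\gamma_1$ ends. Note that $\gamma_2$ also reads at least two copies of $r$.

Since $|r|\geq s$, the path $\gamma_1$ contains a cycle which reads a non-empty factor of the second copy of $r$. Traversing it twice gives a path $\gamma_1'$ with input $0r0r'$, where $r'$ is longer than $r$ and contains neither $0$ nor $1$. No word of $V$ has this prefix. So for every path $\delta$ from $q$ to a final state, the input of $\gamma_1'\delta$ lies in $V^{\mathrm c}\subseteq U$, and $\gamma_1'\delta$ has value $1$. Thus all these paths $\delta$ have the same value, which is that of $\gamma_2$.

In the same way, repeating a cycle in the last but one copy of $r$ turns $\gamma_2$ into a path whose input is not a suffix of any word of $V$. Hence all paths from the initial state to $q$ have the same value as $\gamma_1$. As $\gamma_1\gamma_2$ has value $1$, we conclude that $q\in Q_1$, as claimed.

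It follows that
\[W=\tau(V^{\mathrm c})\ \cup\ R\ \cup\bigcup_{|r|<s}\tau(\psi_r(N_r)).\]
This is a finite union of non-generators, so $W$ is a non-generator by Theorem~\ref{thm:Greibach}. This contradicts Proposition~\ref{prop:basic}.
\end{proof}

Together with Remark~\ref{rmk:enumerable}, this gives the following characterisation.

\begin{corollary}
A family of languages is dominated by a single non-generator if and only if it is contained in an enumerable family of non-generators.
\end{corollary}

\subsection{Cones closed under substitution}

Fix a non-generator $K\subseteq\Sigma^*$. Given an alphabet $\Omega$, which we take to be disjoint from $\Sigma$, let $\Omega'$ be a primed copy of $\Omega$ and put $\Lambda=\Sigma\sqcup\Omega\sqcup\Omega'\sqcup\{\$\}$. For $N\subseteq\Omega^*$ let $N'$ be its primed copy, and define languages over $\Lambda$ by
\begin{align*}
\Phi(N)&=\{x_0\alpha_1x_1\cdots\alpha_kx_k\mid k\geq0,\ \alpha_i\in\Omega,\ \alpha_1\cdots\alpha_k\in N,\ x_i\in(N'\$)^*\},\\
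\Psi(N)&=K\cup\Phi(N).
\end{align*}
The operation $\Psi$ preserves inclusions and can be carried out effectively on grammars. By Theorem~\ref{thm:Greibach} it takes non-generators to non-generators. The operation $\Phi$ is a variant of the syntactic substitution of \cite{GreibachChains}, and has the same purpose.

\begin{lemma}\label{lem:Phi}
If $L\subseteq\Omega^*$ dominates $\Phi(L)$, then $\cC(L)$ is closed under substitution.
\end{lemma}

\begin{proof}
Let $\tau$ be a transducer, and let $\sigma$ be a substitution with $\sigma(\xi)=\tau_\xi(L)$ for each output letter $\xi$ of $\tau$. We may assume that all these transducers have input alphabet $\Omega$. Replace each edge of $\tau$ from $p$ to $q$ whose output is a letter $\xi$ as follows. Take a new copy of $\tau_\xi$ which reads primed letters. Join $p$ to its initial state by an edge with the original input and empty output. Join each of its final states to $q$ by an edge with input $\$$ and empty output. With the initial and final states of $\tau$, the resulting transducer maps $\Phi(L)$ onto $\sigma(\tau(L))$.
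\end{proof}

\begin{lemma}[Fixed point]\label{lem:fixed}
There are an alphabet $\Omega$, languages $L\subseteq\Omega^*$ and $V\subseteq\Omega^+$, an integer $m\geq3$ and an injective uniform morphism $\theta\colon\Lambda^*\to\Omega^*$ such that
\begin{enumerate}
\item $L$ is context-free and $V^{\mathrm c}$ is linear;
\item $\theta(\Lambda^+)\subseteq V$, and $m$ divides the length of every word of $V$;
\item $L=V^{\mathrm c}\cup\theta(\Psi(L))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kleene's recursion theorem, a Turing machine may be given access to its own description (see for example \cite[Section 6.1]{Sipser}). So there is a machine $\cM$ which runs forever on every input except $0$, and on input $0$ does the following. It obtains its own description and computes a grammar for $L=U(\cM)$, using Lemma~\ref{lem:U}. It then chooses an injective uniform morphism $\beta\colon\Lambda^*\to\{0,1\}^*$ and computes a grammar for $\beta(\Psi(L))$. Finally it halts with the pair of words given by Theorem~\ref{thm:hardest} for this language.

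Each of these steps terminates, so $\cM$ has exactly one record $r$, and $N_r=\beta(\Psi(L))\setminus\{\varepsilon\}$. Take $V=V_r$, $m=|r|+1$ and $\theta=\psi_r\circ\beta$. The first two statements are immediate. The third follows from the definition of $U(\cM)$, since $\varepsilon\in V^{\mathrm c}$.
\end{proof}

Fix the objects given by Lemma~\ref{lem:fixed}. To see that $L$ is a non-generator we approximate it from above, by
\[L_0=\Omega^*,\qquad L_{n+1}=V^{\mathrm c}\cup\theta(\Psi(L_n)).\]
By induction, each $L_n$ contains $L$ and is a non-generator. We shall show that a transducer with $n$ states which maps $L$ into $W$ also maps $L_n$ into $W$.

Let $\bS=F\sqcup\{\bot,\top\}$. The \emph{class} of a subset of $F$ is $\bot$ if the subset is empty, its unique element if it is a singleton, and $\top$ otherwise. Unions and products of subsets induce arbitrary sums and finite products on $\bS$, and products distribute over sums. The sum is the least upper bound for the order in which $\bot<z<\top$ for all $z\in F$, and distinct elements of $F$ are incomparable. A product of elements different from $\bot$ is different from $\bot$, and lies in $F$ only if every factor does.

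A \emph{representation} of $\Omega^*$ on a finite set $Q$ is a monoid morphism $\mu$ from $\Omega^*$ to the $Q\times Q$ matrices over $\bS$. For $N\subseteq\Omega^*$ we put $\mu(N)=\sum_{w\in N}\mu(w)$. Then $\mu(N_1N_2)=\mu(N_1)\mu(N_2)$ and $\mu(N^*)=\sum_{k\geq0}\mu(N)^k$.

\begin{lemma}\label{lem:approx}
If $\mu$ is a representation of $\Omega^*$ on $Q$ and $|Q|\leq n$, then $\mu(L_n)=\mu(L)$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being vacuous. Assume the statement holds for $n$. We first show that
\begin{equation}\label{eq:Psi}
\nu(\Psi(L_n))=\nu(\Psi(L))
\end{equation}
for every representation $\nu$ of $\Lambda^*$ on a set of size at most $n$. The inductive hypothesis, applied to $\alpha\mapsto\nu(\alpha')$, gives $\nu(L_n')=\nu(L')$. So the matrices $\nu((L_n'\$)^*)$ and $\nu((L'\$)^*)$ are equal; call this matrix $\mathbf Y$. Define a representation $\lambda$ of $\Omega^*$ by $\lambda(\alpha)=\nu(\alpha)\mathbf Y$. Using the inductive hypothesis again,
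\[\nu(\Phi(L_n))=\mathbf Y\lambda(L_n)=\mathbf Y\lambda(L)=\nu(\Phi(L)).\]
Adding $\nu(K)$ gives \eqref{eq:Psi}.

Now let $|Q|\leq n+1$. As $L\subseteq L_{n+1}$, it is enough to prove the following. Let $w=\alpha_1\cdots\alpha_k\in L_{n+1}$, let $p=p_0,p_1,\dots,p_k=q$ be elements of $Q$, and put
\[z=\mu(\alpha_1)_{p_0p_1}\cdots\mu(\alpha_k)_{p_{k-1}p_k}.\]
Then $z\leq\mu(L)_{pq}$. We may assume that $z\neq\bot$, that $\mu(L)_{pq}\neq\top$ and that $w\notin L$. Thus $w\in V$ and $w=\theta(y)$ for some $y\in\Psi(L_n)$. Let $\ell$ be the common length of the images of letters under $\theta$, which is a multiple of $m$, and put
\[Q_0=\{p_j\mid j\in[0,k]\text{ is divisible by }\ell\}.\]
Note that $p,q\in Q_0$.

Suppose $Q_0\neq Q$, so that $|Q_0|\leq n$. Let $\nu$ be the representation of $\Lambda^*$ on $Q_0$ which sends each letter $\xi$ to the $Q_0\times Q_0$ submatrix of $\mu(\theta(\xi))$. By \eqref{eq:Psi} and Lemma~\ref{lem:fixed},
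\[z\leq\nu(y)_{pq}\leq\nu(\Psi(L_n))_{pq}=\nu(\Psi(L))_{pq}\leq\mu(\theta(\Psi(L)))_{pq}\leq\mu(L)_{pq}.\]

Suppose instead that $Q_0=Q$. Then $p_1=p_j$ for some $j$ divisible by $\ell$. Cutting at positions $1$ and $j$ gives factorisations $w=w_1w_2w_3$ and $z=z_1z_2z_3$, in which the middle part starts and ends at $p_1$ and $|w_2|=|j-1|\equiv\pm1\pmod m$. Since $m\geq3$ and $m$ divides $|w|$, neither $w_1w_2^2w_3$ nor $w_1w_2^3w_3$ has length divisible by $m$. Both words therefore lie in $V^{\mathrm c}\subseteq L$, and so $z_1z_2^2z_3$ and $z_1z_2^3z_3$ are at most $\mu(L)_{pq}$. These products are not $\bot$, and $\mu(L)_{pq}$ is not $\top$, so
\[z_1z_2^2z_3=z_1z_2^3z_3=\mu(L)_{pq}\in F.\]
Hence $z_1,z_2,z_3\in F$ and $z_2=1$, which gives $z=\mu(L)_{pq}$.
\end{proof}

\begin{theorem}\label{thm:closed}
For every non-generator $K$ there is a non-generator $L$ such that $\cC(L)$ contains $K$ and is closed under substitution.
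\end{theorem}

\begin{proof}
Take $L$ as in Lemma~\ref{lem:fixed}. We have $\varepsilon\in L$, so $\varepsilon\in\Phi(L)$, and it follows from that lemma that $\theta^{-1}(L)=\Psi(L)$. Intersecting $\Psi(L)$ with $(\Lambda\setminus\Sigma)^*$ gives $\Phi(L)$. Intersecting it with $\Sigma^*$ or $\Sigma^+$, according as $\varepsilon\in K$ or not, gives $K$. So $K\in\cC(L)$, and $\cC(L)$ is closed under substitution by Lemma~\ref{lem:Phi}.

Suppose for contradiction that $\tau(L)=W$, where $\tau$ has state set $Q$ and initial state $q_0$. For $\alpha\in\Omega$, let $\mu(\alpha)_{pq}$ be the class of the set of values of the paths from $p$ to $q$ with input $\alpha$. This defines a representation $\mu$ of $\Omega^*$ on $Q$. Define a matrix $\mathbf X$ in the same way from the paths with empty input, including those of length zero. For any $N\subseteq\Omega^*$, the image of $\tau(N)$ in $F$ has class
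\[\sum_{q\text{ final}}\bigl(\mathbf X\,\mu(N)\bigr)_{q_0q}.\]
This class is $1$ for $N=L$. By Lemma~\ref{lem:approx} it is also $1$ for $N=L_n$ with $n=|Q|$. Hence $W=\tau(L)\subseteq\tau(L_n)\subseteq W$. So the non-generator $L_n$ dominates $W$, a contradiction.
\end{proof}

\begin{corollary}
There is an infinite strictly increasing chain of substitution-closed principal cones lying strictly between the regular and the context-free languages.
\end{corollary}

\begin{proof}
Applying Theorem~\ref{thm:closed} to $\{a^nb^n\mid n\in\N_0\}$ gives one such cone. Given such a cone $\cC(L)$, Corollary~\ref{cor:main} provides a non-generator $M\notin\cC(L)$. The language $0L\cup1M$ dominates $L$ and $M$, and is a non-generator by Theorem~\ref{thm:Greibach}. Applying Theorem~\ref{thm:closed} to it gives the next cone.
\end{proof}

\subsection{Discussion}

We close with two comments on the proof of Corollary~\ref{cor:main}.

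\subsubsection{Explicit hierarchies}
One might hope for a proof which exhibits non-generators $K_0,K_1,\dots$ and shows that any context-free language dominating all of them is a generator. By Theorem~\ref{thm:bound}, no computable sequence of grammars gives such languages. This explains the appearance of an undecidable problem in Section~\ref{sec:main}.

\subsubsection{Computing the missing language}
The proof is nevertheless effective. Given a grammar for a non-generator $L$, we can write down a program which lists the set $\cI$ in the proof of Theorem~\ref{thm:main}, for $\cF=\cC(L)$. The halting problem many-one reduces to Post's correspondence problem, so the set of instances with no solution is productive (see for example \cite{Rogers}). That is, from a program which lists some of these instances we can compute one which it omits. Hence there is an algorithm which, given a grammar for a non-generator $L$, outputs a grammar for a non-generator $M_I$ that $L$ does not dominate.

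\end{document}
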